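# Davenport's problem on value sets of polynomials over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs of rational polynomials with the same value set modulo almost every prime. This settles a problem of Davenport from the 1960s and proves a conjecture of Müller.

## 1. Introduction

Call nonconstant $f,g\in\mathbb Q[X]$ *Kronecker conjugate* if $f(\mathbb F_p)=g(\mathbb F_p)$ for all but finitely many primes $p$. Davenport asked for all such pairs; see [F12] for the history.

**Previous results.** Fried [F73] proved that $f$ and $g$ differ by a linear substitution if $f$ is indecomposable. Müller [M98] extended this to composition length two, and Müller and Völklein [MV] gave further sufficient conditions. The conclusion fails for $X^8$ and $16X^8$. Müller found that this example extends to the Dickson polynomials $D_8(X,d)$, where $D_n(y+d/y,d)=y^n+(d/y)^n$. His conjecture, amended to include them, is that these degree 8 examples account for all failures (see [M98] and [F12, Example 2.2]). To my knowledge the general case was open.

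**Theorem.** *Nonconstant $f,g\in\mathbb Q[X]$ are Kronecker conjugate if and only if*

(I) $g=f\circ\lambda_1$, *or*

(II) $f=h\circ D_8(X,d)\circ\lambda_1$ *and* $g=h\circ D_8(\sqrt2X,d)\circ\lambda_2$,

*for some $h\in\mathbb Q[X]$, $d\in\mathbb Q$ and linear $\lambda_1,\lambda_2\in\mathbb Q[X]$.*

In particular, (I) holds whenever $8\nmid\deg f$. Kronecker conjugate polynomials over $\mathbb Q$ also always have the same permutation character (see §2).

**Method.** We use the key idea of Behajaina, König and Neftin's solution of the Davenport–Lewis–Schinzel problem [BKN], which König has since used to complete the Hilbert–Siegel problem over $\mathbb Q$ [K]. A relation between two polynomials forces a block kernel to be diagonal, while the normal closure of inertia at infinity forces it to be large. Lemma 4 is a version of the argument of [BKN, §5].

The theorem of [BKN] does not itself suffice, since it gives no information once $f$ and $g$ share a left factor. We apply its idea to individual Kummer characters, and obtain diagonality from elements with few fixed points.

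## 2. Set-up

Let $A$ and $G\trianglelefteq A$ be the absolute Galois groups of $\mathbb Q(t)$ and $\overline{\mathbb Q}(t)$. The *roots of $a$* are the roots of $a(X)-t$. Let $N_a$ be the kernel of $G$ on them, and put $\operatorname{Mon}(a)=G/N_a$. We freely lift elements of $\operatorname{Mon}(a)$ to $G$. The letter $\mu$ denotes a linear polynomial.

A polynomial $\mu\circ D_M(X-\beta,d)$ with $M\ge2$ is *Dickson*, with *centre* $\beta$. It is *cyclic* if one can take $d=0$. An indecomposable polynomial that is not Dickson is *big*. A polynomial with a quadratic right factor is *symmetric*.

We use four known results.

**(F1)** [F73, M98] Polynomials $f,g$ are Kronecker conjugate if and only if the same elements of $A$ fix a root of $f$ and a root of $g$.

**(F2)** (Grunwald–Wang [AT, Ch. X]) A nonzero rational number that is an $n$-th power modulo almost all primes lies in $\mathbb Q^{\times n}$, or else $8\mid n$ and it lies in $2^{n/2}\mathbb Q^{\times n}$.

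**(F3)** [M95] If $e\in\mathbb Q[X]$ is big of degree $q$, then $\operatorname{Mon}(e)$ is $S_4$, or $A_q$ or $S_q$ with $q\geq5$, or one of $\mathrm{PGL}_2(5)$, $\mathrm{P\Gamma L}_2(8)$, $\mathrm{P\Gamma L}_2(9)$ with $q=6,9,10$. Up to rational linear changes, the exceptional polynomials of even degree are
$$X^4(X^2+6X+25)\quad\text{and}\quad(X^2-405)^4(X^2+50X+945).$$
This is our only use of the classification of finite simple groups.

**(F4)** (Ritt [ZM, Theorem 2.17]) If $r'\circ e=e'\circ r$, where $e$ is big and $\deg r=\deg r'>1$ is prime to $\deg e$, then $r$ is cyclic.

**Labels.** As in Fried's branch cycle argument, expand roots as Puiseux series at infinity. Let $\iota\in G$ generate inertia there. For $u\in\widehat{\mathbb Z}^\times$, let $\sigma_u\in A$ act on the coefficients with cyclotomic character $u$.

The roots of a monic $a$ of degree $m$ are $z_j=\iota^jz_0$ for $j\in\mathbb Z/m$, where $z_0=t^{1/m}+\cdots$. We identify roots with their labels. If $\sigma_u$ fixes the coefficients of $a$, then $\sigma_uz_j=z_{uj}$.

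For $j\in\{-1,3,5\}$, let $\tau_j=\sigma_u$, where $u=j$ in $\mathbb Z_2$ and $u=-1$ at all odd primes. Take $\tau=\tau_{-1}$ to be complex conjugation.

Block systems are coset partitions of $\mathbb Z/m$, so there is at most one of each size. For rational $a$ they correspond to decompositions $a=a_1\circ e$ over $\mathbb Q$. *The block of $e$* is the one containing $z_0$. The element $\rho=\iota^{\deg a_1}$ is a full cycle on every block.

If $G_{z_0}$ fixes $z_{m/2}$, then $z_{m/2}=2\beta-z_0$ for a constant $\beta$, so $a$ is symmetric.

**Lemma 1** (cf. [F73, M98]). *Kronecker conjugate $f,g$ have the same degree $n$, the same splitting field and the same block sizes. Their left factors of equal degree are Kronecker conjugate. After rational linear substitutions in $f$ and $g$ and a common rescaling, neither has an $X^{n-1}$ term, $f$ is monic, and $g$ has leading coefficient $1$, or $2^{n/2}$ with $8\mid n$.*

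*Proof.* The powers of $\iota$ with a fixed point determine the degree. For $N\trianglelefteq A$, an element $\sigma$ fixes an $N$-orbit exactly when some element of $\sigma N$ has a fixed point. So the condition in (F1) passes to the sets of $N$-orbits, which therefore have equal size. The kernel on a block system is transitive on each block. Taking these kernels for $N$ proves the first two sentences.

If $f$ is monic, every automorphism of $\overline{\mathbb Q}$ fixes a root of $f$. It therefore fixes an $n$-th root of the leading coefficient of $g$. Apply (F2). ∎

**Sufficiency of (II).** An element with cyclotomic character $u$ acts on the roots $\zeta_8^jy+d\zeta_8^{-j}/y$ of $D_8(X,d)$ by $j\mapsto\pm uj+s$. On these roots divided by $\sqrt2$ it acts in the same way, except that $s$ becomes $s+4$ when $u\equiv\pm3\pmod 8$. In that case $4\in(\pm u-1)\mathbb Z/8$. So the numbers of fixed points always agree, and this persists after composing with $h$.

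## 3. Kummer classes

A *class mod $k$ on the $z$-line* is a finite sum $\xi=\sum k_c[c]$, with $c\in\overline{\mathbb Q}$ and $k_c\in\mathbb Z/k$. For each root $z$ of $a$, the $k$-th root of $\prod(z-c)^{k_c}$ defines a character $\xi_z:G_z\to\mathbb Z/k$. Every character arises in this way. The *degree* $\sum k_c$ is its value on $\iota^{\deg a}$.

We say that $\xi$ is *split by $a$* if it vanishes on $N_a$. It is *diagonal* on a block if the restrictions $\xi_z|_{N_a}$ agree for $z$ in that block. The set of all $z$ with $\xi_z=\xi_{z_0}$ on $N_a$ is itself a block.

We often use the following *descent*. Let $w=e(z)$, and let $H\trianglelefteq G_w$ be transitive on the block. A homomorphism on $G_z$ that is trivial on $H_z$ extends to $G_w=HG_z$, trivially on $H$.

Say that $e$ *continues* $\{c,c'\}$ if $e=\mu\circ D_q(X-\beta,d)$ and $\{c,c'\}=\{\beta\pm2\sqrt d\}$. For $q=2$ this means $c+c'=2\beta$. If $e$ continues the critical values of $D_M(X,d)$, then $e\circ D_M(X,d)=\mu\circ D_{qM}(X,d)$.

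**Lemma 2.** *Let $\deg e=q\ge2$ and $c\ne c'$.*

(a) *Modulo an odd prime $p$, the class $[c']-[c]$ is not the pullback under $e$ of a class of degree $0$.*

(b) *Suppose $[c]+[c']$ mod $2$ is the pullback of $\eta$. If $\deg\eta=0$, then $e$ continues $\{c,c'\}$. Otherwise $e=\mu\circ((X-c)(X-c')Q^2)$ for a polynomial $Q$.*

*Proof.* Any $r$ finite fibres of $e$ contain at least $(r-1)q+1$ points. In (a), two fibres would contain at most $2+(2q-2)/p$ points, which is too few.

In (b), the $r$ fibres over the support of $\eta$ contain at most $rq/2+1$ points, so $r\le2$. The case $r=1$ is the second alternative. For $r=2$ we may normalise so that $e^2-4=(X-c)(X-c')Q^2$. This is the equation characterising Chebyshev polynomials. ∎

A noncyclic Dickson polynomial has dihedral monodromy. The sum of its two critical values, as a class mod $2$, is the character that detects reflections.

**Lemma 3.** *Let $f=a\circ b$ with $b$ noncyclic Dickson, and put $\delta=\iota^{\deg a}$. Let $U\trianglelefteq\operatorname{Mon}(f)$ contain $\delta$. Suppose each $v\in U$ acts on the fibre over each root $z$ of $a$ as a power $\delta^{\ell_z(v)}$. Then $\{z:\ell_z=\ell_0\}$ is a block. If it is nontrivial, its right factor continues the critical values of $b$.*

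*Proof.* The group $G$ permutes the pairs $\pm\ell_z$, and $\ell_z(\delta)=1$, so the set is a block. Its stabiliser acts on $\pm\ell_0$ by a sign character. This character extends the reflection character and is trivial on inertia at infinity. Apply Lemma 2(b). ∎

Now let $e=\mu\circ D_M(X-\beta,d)$ be a right factor of $a$, taking $d=0$ if $M=2$. Write $z_0=\beta+y+d/y$. Then $N_a$ fixes $y$, and $\rho$ multiplies $y$ by a primitive $M$-th root of unity. We pull classes back to the $y$-line, and ignore the fixed point $0$ when describing supports. Thus for $d\neq0$ a point $[c]$ becomes $[y_0]+[d/y_0]$.

**Lemma 4.** *Let $\xi$ be a class mod $k$ on the $y$-line.*

(a) *If $\xi$ is split by $a$, then $(\rho-1)^2\xi=0$. If moreover $d=0$, then $(\rho-1)\xi=0$.*

(b) *If $\xi$ is diagonal on the block of $e$, then $(\rho-1)\xi$ is split. If also $\gcd(k,M)=1$, then $\rho\xi=\xi$.*

(c) *Let $M$ be an odd prime. If $[c]$ or $[c]+[c']\ne0$ is diagonal mod $2$, then its points lie in $\{\beta\pm2\sqrt d\}$. If $[c]$ is diagonal mod $4$, then $d=0$ and $c=\beta$.*

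*Proof.* We have $((\rho-1)\xi)(\gamma)=\xi([\gamma,\rho])$. In $\operatorname{Mon}(a)$, the element $\rho$ lies in the abelian normal subgroup of elements that rotate every block. If $d=0$, it is central. This proves (a), and (b) follows.

In (c), the support on the $y$-line has $0,1,2$ or $4$ points. It is a union of orbits of size $M$, so it is empty. ∎

## 4. Big factors

Let $a=a_1\circ e\in\mathbb Q[X]$ be monic, with $e$ big of degree $q$. Let $S$ be the socle of $\operatorname{Mon}(e)$, and let $K$ be the kernel of $\operatorname{Mon}(a)\to\operatorname{Mon}(a_1)$. Since $\rho\in K$, the group induced by $K$ on a block contains $S$, and equals $S_4$ if $q=4$.

The nonabelian $S$ in (F3) have the following properties.

- Every coset of $S$ contains a fixed-point-free element. Indeed $S$ is 2-transitive, so on a coset the number of fixed points has mean $1$ and is not constant.
- $S$ contains an element with exactly one fixed point. So does the odd coset of $A_q$.
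- For $A_5$ and the three exceptional groups, the involution induced by $\tau$ on the block of $e$ lies in $S$.

**Lemma 5.** *There is a normal subgroup $T\le K$ of $\operatorname{Mon}(a)$ that contains $\rho^2$ and is a direct product of copies of $S$. Each block is moved, transitively, by exactly one factor.*

*If $S=V_4$, the factors are pairwise nonisomorphic irreducible $K$-modules.*

*If $S$ is nonabelian, then $T=K\cap S^{\deg a_1}$. The set $\{z:T_z=T_{z_0}\}$ is a block, whose size $k$ is the number of blocks moved by one factor. If $k>1$, its right factor is cyclic.*

*Proof.* For $q=4$, each block carries an absolutely irreducible $K$-module $V_4$. An isomorphism between two of these is unique. It matches their nonzero $\rho$-fixed vectors, which are the components of $\rho^2$. Let $T$ consist of the tuples compatible with all these isomorphisms. It is multiplicity free, hence generated by $\rho^2$ as a $K$-module.

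For nonabelian $S$, the group $T=K\cap S^{\deg a_1}$ is subdirect, hence a product of diagonal copies of $S$. It contains $\rho^2=[\tau,\rho]$.

The actions of one factor on its various blocks are isomorphic. Indeed, $S$ has a single class of subgroups of index $q$, unless $S=A_6$ and $q=6$. In that case $\rho$ is a 6-cycle on every block, which excludes the outer twist.

So the stated block has size $k$ and meets the block of $e$ in one point. Hence $\gcd(k,q)=1$, and (F4) applies. ∎

For rational $c,c'$ we extend the character $[c]+[c']$ to $A_z$ using $\sqrt{(z-c)(z-c')}$. At $z_0$ and $z_{m/2}$ it vanishes on every $\sigma_u$.

**Lemma 6.** (a) *Suppose $a$ is not symmetric. Then $\tau_jG$ contains an element with exactly one fixed root for $j=-1,3$, and also for $j=5$ if $S$ is nonabelian.*

(b) *Suppose $\epsilon=[c]+[c']\neq0$ mod $2$ is split by $a$. Then $\epsilon$ is the pullback under $e$ of a class of degree $1$ that is trivial on $T$. In particular $e=\mu\circ((X-c)(X-c')Q^2)$.*

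(c) *If moreover $c,c'\in\mathbb Q$, then $S$ is $V_4$ or $A_q$, and $\tau G$ contains an element with exactly one fixed root and $\epsilon=1$. For $S=A_q$ there is also such an element with $\epsilon=0$.*

*Proof.* (a) Let $S$ be nonabelian. Then $k$ is odd. The blocks fixed by $\tau_j$ have labels of 2-power order, so they are moved by distinct factors of $T$. In the exceptional cases $\tau_j$ acts as $\tau$ on the block of $e$. By the properties listed above, a suitable element lies in $\tau_jT$.

Let $S=V_4$. Then $\tau_j\rho$ is even on the block of $e$. It fixes at most one other block, and is odd there. Multiply it by an element of $[K,K]$ to get a 3-cycle on the first block. Then multiply by an element of $T\le[K,K]$ to get a 4-cycle on the second.

(b) We claim that $\epsilon$ vanishes on $T_z$. For $V_4$ we have $T_z=[T_z,K_z]$. For $A_q$ and $\mathrm{PSL}_2(8)$, the group $T_z$ has no subgroup of index $2$. In the two other cases, some $\gamma\in K_z$ induces a generator of a split torus of $\mathrm{PGL}_2(q-1)$. Then $\gamma^2\in T_z$ generates the abelianisation of $T_z$, and $\epsilon(\gamma^2)=0$. Now descend and use Lemma 2(b).

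(c) The real polynomial $(X-c)(X-c')Q^2$ has two critical fibres containing real points: the fibre over $0$ and the fibre over its negative minimum. The exceptional sextic is nonnegative and has critical values $0$ and $-50000/27$, so it is excluded. The exceptional polynomial of degree $10$ has only one fibre with exactly two points of odd multiplicity, and these points are not real.

For $A_q$, argue as in (a) in the cosets $\tau\rho T$ and $\tau T$. For $V_4$, use the element of $\tau\rho[K,K]$ found in (a). The descended class takes the value $1$ on $\rho$, which gives the stated values of $\epsilon$. ∎

## 5. Functionals that select a value

The next lemma is a finite-field analogue of the Gleason–Kahane–Żelazko theorem. Let $p$ be an odd prime, $H=\mathbb Z/p^k$, and $J=H$ or $H\times\mathbb Z/2$. For $k\ge1$, put $\Delta F(z)=F(z+p^{k-1})-F(z)$.

**Lemma 7.** *Let $V$ be a translation-invariant space of functions $J\to\mathbb F_p$ containing the constants. Let $L:V\to\mathbb F_p$ be linear, with $L(F)\in F(J)$ for all $F$. Assume $V$ and $L$ are invariant under $z\mapsto-z$. Then there is $s\in J$ with $2s=0$ such that $L(F)=F(s)$ in each of these cases:*

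1. *$F$ is not surjective;*
2. *$k\geq1$ and $F\in\Delta V$;*
3. *$k=0$ or $\Delta^2V\ne0$.*

*If $s\ne0$, then $V$ contains the sign character of $J$.*

*Proof.* The translation-invariant spaces of functions on $H$ form a chain, whose least nonzero member is the constants. Decompose $V$ under $\mathbb Z/2$ into two such spaces $V_+,V_-$, with functionals $L_+,L_-$. If $V_-\ne0$, then $L_-(1)=\pm1$. Translating by a suitable $s$, we may assume $L_-(1)=1$.

Rename the two spaces so that $V_1\supseteq V_2$. The hypothesis gives
$$F_1(z)\ne\pm F_2(z)\text{ for all }z\in H\quad\Longrightarrow\quad L_1F_1\ne\pm L_2F_2.\tag{1}$$
In particular $L_iF\in F(H)$.

The case $k=0$ is clear. Otherwise let $H_1\le H$ have order $p$. If $\Delta V=0$, pass to $H/H_1$ and use induction. So assume $V_1\supsetneq\ker\Delta$.

*Step 1: $L_iF=F(0)$ on $V_i\cap\ker\Delta$.* The functional $L_1$ takes values in $\{0,1\}$ on indicators of unions of $H_1$-cosets. Since $p$ is odd, it is evaluation on one coset. By symmetry that coset is $H_1$. If $F_2\in V_2\cap\ker\Delta$ and $L_2F_2=0$, apply (1) with $F_1$ the indicator of the zero set of $F_2$. This gives $F_2(0)=0$.

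If $\Delta^2V=0$, all functions are affine on each coset. Then $\ker\Delta$ contains $\Delta V$ and every nonsurjective $F$, and we are done. So assume $\Delta^2V_1\neq0$.

*Step 2: if $\Delta^2V_i\ne0$, then $L_iF=F(0)$ on $V_i$.* Here $V_i$ contains $\ker\Delta^2$ and every function that is a monic quadratic on each coset.

Suppose $F$ is nonsurjective on every coset other than $H_1$. Adding constants on those cosets does not change $L_iF$, and can make $F$ avoid $L_iF$ there. Hence $L_iF\in F(H_1)$.

Apply this to $F+jE$ for $j\in\mathbb F_p$, where $F$ is quadratic on each coset and $E\in\ker\Delta^2$ vanishes on $H_1$. Since $F(H_1)\ne\mathbb F_p$, we get $L_iE=0$. Any $F\in V_i$ can be made noninjective on the other cosets by adding such an $E$. Thus $L_iF\in F(H_1)$ always, and $L_iF$ depends only on the polynomial $F|_{H_1}$.

We induct on its degree $r$. Symmetry handles $r\le1$. For $r\ge2$, there is a constant $\gamma$ with $L_iF=F(0)+\gamma$ for all monic $F$ of degree $r$. Translating $F$ gives $F(H_1)+\gamma\subseteq F(H_1)$. A noninjective $F$ then forces $\gamma=0$.

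*Step 3: the case $\Delta V_2\ne0=\Delta^2V_2$.* Suppose $L_2F_2\ne F_2(0)$. Take the even part of $F_2$ and subtract an element of $\ker\Delta$. We may then assume that $L_2F_2\ne0$, and that $F_2=\alpha j$ in a coordinate $j$ on each coset, with $\alpha=0$ on $H_1$.

On each coset put $F_1=j^2+\beta$, with $\alpha^2-4\beta$ a nonsquare. Then $F_1\ne\pm F_2$ everywhere. By scaling $F_2$ beforehand we can arrange $L_2F_2=F_1(0)=L_1F_1$. This contradicts (1). ∎

## 6. Proof of the theorem: big right factors

We induct on $n$, the case $n=1$ being trivial. Normalise $f,g$ as in Lemma 1, and let $\mathcal X,\mathcal Y$ be their sets of roots. A *derangement* is an element with no fixed point in $\mathcal X$, or equivalently in $\mathcal Y$.

By (F3), one of four cases holds:

- $f$ has a nonsolvable indecomposable right factor (§6.1);
- $f$ has a Dickson right factor of odd prime degree (§7);
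- the only indecomposable right factor of $f$ has degree $4$ (§6.2);
- the only indecomposable right factor of $f$ has degree $2$ (§8).

In this section $K$ is the kernel of $\operatorname{Mon}(f)=\operatorname{Mon}(g)$ on the blocks of the right factor in question. By Lemma 1 it is the same for $f$ and $g$.

### 6.1. A nonsolvable right factor

The group $T$ of Lemma 5 is the last term of the derived series of $K$, so it too is common to $f$ and $g$. As in that lemma, the maps $x\mapsto T_x$ and $y\mapsto T_y$ send $\mathcal X$ and $\mathcal Y$ onto the same $A$-set $\mathcal W$. Thus $f=h\circ r$ and $g=h\circ r'$, where $\mathcal W$ is the set of roots of $h$.

Let $\sigma$ fix $w\in\mathcal W$, and let $S_1$ be the factor of $T$ that moves $w$. Multiply $\sigma$ by elements of the other factors so that it fixes nothing in $\mathcal W\setminus S_1w$. This does not change its action above $w$.

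Each $S_1$-orbit above $S_1w$ maps bijectively onto $S_1w$. So the new element has a fixed point in $\mathcal X$ exactly when it has one above $w$, and likewise for $\mathcal Y$. Hence $r$ and $r'$ are Kronecker conjugate, and induction finishes this case.

### 6.2. A unique right factor of degree four

Put $P=O_2(K)$. Let $\ell_z,\ell'_z:P\to V_4$ be the actions on the blocks of $\mathcal X$ and $\mathcal Y$, where $z\in\mathbb Z/m$ and $m=n/4$. The element $\tau$ fixes only the block $0$ and, for even $m$, the block $m/2$.

The $K$-modules $V_4$ on these two blocks are not isomorphic. Otherwise $\iota^{m/2}$ would induce an automorphism of $S_3$ whose square is conjugation by a transposition. So $P$ acts independently on the two blocks, and $\tau P$ contains a derangement.

Suppose $\ker\ell_0$ differs from $\ker\ell'_z$ for each fixed block $z$. Then $\ell_0$ maps the intersection of these kernels onto $V_4$. We could then give the derangement a fixed point in $\mathcal X$ but not in $\mathcal Y$. Hence $\ker\ell_0=\ker\ell'_z$ for some $z$.

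The image of $K$ on this pair of blocks is subdirect in $S_4\times S_4$, and the image of $P$ is a diagonal $V_4$. Since $K/P$ is metabelian, the image of $K$ is a diagonal $S_4$. So $K_x=K_y$ for some $x\in\mathcal X$ and $y\in\mathcal Y$.

The block $\{x':K_{x'}=K_x\}$ meets a block of size four in one point. It therefore has odd size, and so is trivial. Thus $A_y\le A_x$, which gives $\mathbb Q(x)=\mathbb Q(y)$ and (I).

## 7. A Dickson right factor of odd prime degree

Write $f=a\circ b$, with $b=D_p(X,d)+c$ and $\deg a=m$. Let $g_1$ be whichever of $g(X)$ and $g(X/\sqrt2)$ is monic. We allow replacing $g(X)$ by $g(-X)$. By induction we may then write
$$g_1=a\circ b',\qquad b'=D_p(X,d')+c',\qquad c',d'\in\mathbb Q(\sqrt2).$$
If $a$ is symmetric with centre $\beta$, we may also *flip*, replacing $b'$ by $2\beta-b'(-X)$. We first show that $b=b'$ up to a flip.

Put $\delta=\iota^m$. Let $P$ be the normal Sylow $p$-subgroup of the kernel of $\operatorname{Mon}(f)\to\operatorname{Mon}(a)$. An element $v\in P$ acts on the fibres of $\mathcal X$ and $\mathcal Y$ over $z$ as $\delta^{\ell_z(v)}$ and $\delta^{\ell'_z(v)}$.

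Let $H$ be the Sylow $p$-subgroup of $\mathbb Z/m$, and let $J$ be the sum of $H$ and the subgroup killed by $2$. Take $u=1$ in $\mathbb Z_p$ and $u=-1$ elsewhere. Then $\sigma_u$ fixes the fibres over $J$ pointwise and moves all other fibres. Applying (F1) to the elements $\sigma_uv\delta^j$ shows that $\ell(v)$ and $\ell'(v)$ take the same set of values on $J$.

So Lemma 7 applies to $V=\ell(P)|_J$ and $L(\ell(v))=\ell'_0(v)$. The required invariance comes from conjugation by $\iota$ and $\tau$. We obtain $s\in\{0,m/2\}$. If $a$ is symmetric, flip so that $s=0$.

The element $\delta$ is central in $\operatorname{Mon}(f)$ exactly when $d=0$. Hence $d=0$ if and only if $d'=0$.

### 7.1. The case $d\ne0$

Let $U$ be the normal closure of $\delta$. Conjugates of $\delta$ have all $\ell_z=\pm1$. By case 1 of Lemma 7, $\ell'_z=\ell_{z+s}$ on $U$. So Lemma 3 gives the same block $B$ for $b$ and $b'$.

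If $s\in B$, then $\ell'_0=\ell_0$ on $U$, and the two reflection characters agree.

If $s\notin B$, then $|B|$ is odd. Moreover $|B|>1$, since otherwise $G_{z_0}$ would fix $z_s$ and $a$ would be symmetric. The right factor of $B$ has degree at least $3$, so it continues only one pair.

In both cases $b$ and $b'$ have the same critical values. Since the parameters are real, $b=b'$.

### 7.2. The case $d=0$

Put $\chi=[c]$, $\chi'=[c']$ and $\psi=\chi'-\chi$, all mod $p$. Then $\ell_z$ and $\ell'_z$ are the restrictions of $\chi_z$ and $\chi'_z$ to $N_a$.

Suppose that $c\ne c'$, even after a flip. Then $m>1$, since the splitting fields agree. As $c,c'$ are real, they lie in different rotation orbits for every cyclic right factor of $a$.

**Step 1. No indecomposable right factor of $a$ is nonsolvable.**

Otherwise, in the notation of Lemma 5, some $\sigma\in T$ has as its fixed set the block $B'$ of size $k$.

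Let $k>1$. By symmetry, assume $c$ is not the centre of the cyclic factor. By Lemma 4(a), any linear relation among the $\ell_z$ with $z\in B'$ is a multiple of their sum. Hence $\sigma N_a$ contains a derangement.

Multiply this derangement by powers of any $v$ with $\ell'(v)=0$ on $B'$. The products are derangements, so $\ell(v)=0$ on $B'$. Thus some class $\chi-\sum k_j\rho^j\chi'$ is split, where $\rho$ belongs to the cyclic factor. This class is not $\rho$-invariant, contradicting Lemma 4(a).

Let $k=1$. Then $\chi=\chi'$ on $\sigma N_a$, so $\psi$ is split. The group $T_{z_0}$ has a nontrivial abelian quotient of odd order only for $S=A_5$ (degree $5$) and $\mathrm{PSL}_2(8)$. In these cases $\tau$ acts on the block as an element of $S_{z_0}$, whereas $\psi(\tau\gamma\tau)=-\psi(\gamma)$. So $\psi$ vanishes on $T_{z_0}$ in every case, and it descends. The descended class has degree $0$ because $\rho^2\in T$. This contradicts Lemma 2(a).

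**Step 2. If $a$ has a noncyclic Dickson right factor $e$ of degree $p$, then $(\rho-1)^2\chi$ is not split.**

Let $p\ge5$. The coefficients of $\chi$ on some $\rho$-orbit sum to $1$ or $2$, so $(\rho-1)^{p-1}\chi\ne0$. Now use Lemma 4(a).

Let $p=3$. Then $(\rho-1)^2\chi$ is the class $\nu=[e(c)]$ on the $e(z)$-line. It takes the value $1$ on every conjugate of $\delta'=\iota^{m/3}$. So it suffices to show that the normal closure of $\delta'$ in $\operatorname{Mon}(a)$ has no $G$-invariant functional that is nonzero on $\delta'$.

After a translation, write $a=h\circ D_M(X,d_1)$, with $d_1\neq0$, $3\mid M$ and $M$ maximal. Let $\epsilon$ be the reflection character of $D_M$. The normal closure lies in the $\mathbb F_3G$-module induced from $(-1)^\epsilon$. If $\epsilon$ is not split by $h$, then $N_h$ has no trivial composition factor on this module, and we are done.

Suppose $\epsilon$ is split by $h$. By Lemma 4 and the maximality of $M$, every indecomposable right factor of $h$ is big. Apply Lemmas 5 and 6(b) to one of them. If $S$ is nonabelian, then $k=1$.

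On each block of this factor, the induced module is the permutation module twisted by the descended sign character. That character has degree $1$, and $\iota$ fixes $\delta'$. So the components of $\delta'$ are $\pm(1,-1,\dots,1,-1)$.

For $S=\mathrm{PSL}_2(9)$ these vectors lie in the irreducible Steinberg module, and we are done. In the other cases $S$ has a 2-subgroup whose orbits each contain equally many even and odd labels:

- For $V_4$, take $V_4$.
- For $A_q$, use whichever of $(0\,1)(2\,3)(4\,5)\cdots$ and $(0\,1\,2\,3)(4\,5)\cdots$ is even.
- For $\mathrm{PSL}_2(5)$, the orbits of its five four-groups partition the $15$ pairs. Only three pairs consist of even labels, so some four-group works.

Hence the translates of $\delta'$ under a 2-subgroup of $T$ sum to zero. Every invariant functional therefore kills $\delta'$.

**Step 3. The class $\psi$ is diagonal on the block of some indecomposable right factor $e$ of $a$. If $e$ is noncyclic of degree $p$, then $\psi$ is split.**

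Let $s=0$. By Lemma 7, either $\psi$ is split, or $p\mid m$, $\Delta^2V=0$ and $\psi_{m/p}=\psi_0$ on $N_a$. With Step 2 this gives the claim.

Let $s\neq0$. Write $L(F)=\sum_{z\in J}k_zF(z)$, and put $(\phi F)(x)=\sum k_zF(x+z)$. Then $\phi\ell(v)=\ell'(v)$, so $\phi$ commutes with $G$ on $\ell(P)$. Since $L(1)=1$ and $L(\mathrm{sign})=-1$, the operator $\phi^{|H|}$ is translation by $m/2$.

Thus $G_{z_0}$ fixes $\ell_{m/2}$. It moves $z_{m/2}$, because $a$ is not symmetric. So $\chi$ is diagonal on a nontrivial block. So is $\chi'$, since $\ell'=\phi\ell$. Choose a minimal block inside this one. By Step 2, its factor is not noncyclic of degree $p$.

**Step 4. No such $e$ exists.** Put $q=\deg e$.

*$e$ is cyclic.* Lemma 4 gives $(\rho-1)^2\psi=0$. This is false, since $c,c'$ lie in different orbits and one of them is not the centre.

*$q=4$.* Consider the radicals defining the $\psi_z$, for $z$ in the block. The preimage of $T$ acts on them as a central extension of a 2-group by a group of order dividing $p$. Its Sylow 2-subgroup is characteristic and transitive on the block. So $\psi$ descends. The descended class has degree $0$ since $p\nmid4$, contradicting Lemma 2(a).

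Otherwise $e$ is noncyclic Dickson. On the $y$-line, $\psi$ has coefficients $(1,1)$ or $(2)$ over $c'$, and $(-1,-1)$ or $(-2)$ over $c$.

*$q\ne p$.* By Lemma 4(b), the coefficients are constant on orbits. This needs $q=3$ and three equal coefficients, which is impossible for $p\geq5$.

*$q=p\ge5$.* By Lemma 4(a), the coefficients are affine on each orbit. This needs at least five points or four distinct nonzero coefficients, which is again impossible.

*$q=p=3$.* Write $a=h\circ D_M(X,d_1)$ as in Step 2, and use the $y$ and $\rho$ of $D_M$. By Lemma 4(a), the coefficients of $\psi$ are affine on each orbit. If they are constant on every orbit, then $M=3$ and $\psi=\pm\nu$, contrary to Step 2.

So they are nonconstant on some orbit. This orbit contains $2M/3\le4$ points of the support, including points over both $c$ and $c'$. The involution $y\mapsto d_1/y$ preserves $\psi$ and reverses slopes, so it moves this orbit. Hence $M=3$, and $D_3(c,d_1)=D_3(c',d_1)=v_*$ is not a critical value. Since $c,c'$ are real, $d_1>0$.

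Let $K$ be the kernel of $\operatorname{Mon}(a)\to\operatorname{Mon}(h)$. The character $(\rho-1)\psi:\gamma\mapsto\psi([\gamma,\rho])$ vanishes on $O_3(K)_y$, hence on $K_y$. So it descends to a class on the line $Y=y^3$ that is trivial on $K_Y$. This class is $\pm([Y_0]-[d_1^3/Y_0])$, where $Y_0$ lies over $v_*$.

It defines an $S_3$-extension of $\overline{\mathbb Q}(v)$, where $v=D_3(z,d_1)$. Inertia has order $3$ at $v_*$, order $2$ at the real critical values $v_\pm$ of $D_3$, and is trivial elsewhere. The image of $N_h$ in $S_3$ is normal of order at most $2$, hence trivial.

In particular $\epsilon$ is split by $h$. As in Step 2, $h$ has a big right factor
$$e_1=\mu\circ((X-v_+)(X-v_-)Q^2)$$
of even degree $q_1$. Its group $T_v$ is killed by $\epsilon$ and has no quotient of order $3$. So the $S_3$-extension descends along $e_1$. Every point other than $v_*$ in the fibre of $e_1$ through $v_*$ then has multiplicity divisible by $3$.

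Counting the points in this fibre and in the fibre through $v_\pm$ gives
$$1+\frac{q_1-1}{3}+2+\frac{q_1-2}{2}\ \ge\ q_1+1.$$
So $q_1=4$, and the fibre through $v_*$ contains a triple point. But the fibre through $v_\pm$ is now totally real, so by Rolle's theorem all critical points outside it are simple. This is a contradiction.

### 7.3. The twist by $\sqrt2$

We now have $g_1=f$. If $g=g_1$, then (I) holds. Otherwise $g=f(\sqrt2X)$, $8\mid n$, and $f$ is even. We must show that $f$ has a Dickson right factor of degree $8$.

The left factors of $f$ and $g$ of degree $m$ are not related as in (I), because $2^{n/2}$ is not an $m$-th power. By induction, $a$ has a Dickson right factor $e$ of degree $8$.

Since $f$ is even, $\ell_{z+m/2}=\ell_z$. Put $J_i=H+\langle m/i\rangle$. For $i=2,4$, take $u=i+1$ in $\mathbb Z_2$, $u=1$ in $\mathbb Z_p$, and $u=-1$ elsewhere. On $\mathcal Y=\mathcal X/\sqrt2$, the element $\sigma_u$ acts by $j\mapsto uj+n/2$. Applying (F1) to $\sigma_uP$ shows that $\ell(v)$ takes the same values on $J_i$ as on $J_{2i}\setminus J_i$.

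Suppose translation by $m/i$ is trivial on $\ell(P)$. Then translation by $m/2i$ agrees there with an element of $\mathbb F_p[H]$ whose coefficients sum to $1$. Such an element has $p$-power order, so this translation is trivial too. Hence $\ell_z$ is constant on the block of $e$.

If $d\ne0$, Lemma 3 shows that $e\circ b$ is Dickson. If $d=0$, Lemma 4(b) shows that $[c]$ is invariant under a rotation of order $8$, so $e$ is cyclic with centre $c$. In both cases $f$ has the right factor $D_{8p}(X,d)$, and (II) holds.

## 8. A unique quadratic right factor

Here $n=2m$, and the leading coefficient of $g$ is an $m$-th power. So the left factors of degree $m$ are not related as in (II). By induction,
$$f=a(X^2+c),\qquad g=a(\kappa X^2+c'),\qquad \kappa\in\{\pm1,\pm2\}.$$
Let $\chi_z,\chi'_z:A_z\to\mathbb Z/2$ be the characters of $\sqrt{z-c}$ and $\sqrt{\kappa(z-c')}$. Let $\ell_z,\ell'_z$ be their restrictions to $N_a$. All take the value $1$ on $\delta=\iota^m$. We have $\chi+\chi'=\epsilon+\omega$, where $\epsilon=[c]+[c']$ and $\omega$ is the character of $\sqrt\kappa$.

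By (F1), $\chi_z(\sigma)=1$ at all fixed roots $z$ of $\sigma$ if and only if the same holds for $\chi'$. Note that $\omega(\tau)=\omega(\tau_3)=0$ forces $\kappa=1$.

### 8.1. $a$ is not symmetric and has no big right factor

All indecomposable right factors $e$ of $a$ are Dickson of odd prime degree. None has $c\in\{\beta\pm2\sqrt d\}$. Otherwise $e(X^2+c)$ would be Dickson, and $f$ would have a right factor of odd degree. By Lemma 4(c), the $\ell_z$ are pairwise distinct, and $\epsilon$ can be split only if $c=c'$.

For $j=-1,3$, the element $\tau_j$ fixes only $z_0$ and, for even $m$, $z_{m/2}$. Hence $\tau_jN_a$ contains derangements. Comparing the descriptions of these by $\chi$ and by $\chi'$, and evaluating at $\delta$, gives $\ell'_0=\ell_0$ or $\ell'_0=\ell_{m/2}$. The second would make $a$ symmetric.

So $\epsilon$ is split, and $c=c'$. Evaluating $\chi+\chi'$ at a derangement gives $\omega(\tau_j)=0$. Thus $f=g$.

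### 8.2. $a$ is not symmetric and has a big right factor $e$

If $\sigma$ fixes exactly one root of $a$, then $\epsilon=\omega$ on $\sigma N_a$. By Lemma 6(a), $\epsilon$ is split, and $f=g$ if $c=c'$.

Suppose $c\ne c'$. By Lemma 6(c), $\omega(\tau)=1$ and $\deg e=4$. On $\tau N_a$ we then have $\chi'=\chi+1$ at both fixed roots. So $\chi_0\neq\chi_{m/2}$ throughout this coset, which gives $\ell_0=\ell_{m/2}$. Hence $\chi$ is diagonal on the block of $e$.

Let $\Gamma=\operatorname{Mon}(e(X^2+c))$. The group $N_a$ maps into $\langle\delta\rangle\le\Gamma$, so $T$ maps to $\Gamma/\langle\delta\rangle$. The only possible nontrivial $K$-composition factor of $\ker(\Gamma/\langle\delta\rangle\to S_4)$ is the $V_4$ of this block. So the other factors of $T$ map trivially.

Thus $\Gamma$ has a regular normal subgroup $R$ of order $8$ with $R/\langle\delta\rangle=V_4$. It contains $\rho^2$, of order $4$, and the three involutions of $V_4$ are conjugate. So $R$ is the quaternion group.

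By Lemma 6(b), the fibre of $e$ through $c$ is totally real and critical. By Rolle's theorem and $\operatorname{Mon}(e)=S_4$, some other fibre has a transposition as its branch cycle. In $\Gamma$ this branch cycle is an involution $\gamma$ with four fixed points. So $\gamma$ centralises a subgroup $\langle i\rangle\le R$ of order $4$, and acts nontrivially on $V_4$. It therefore sends $j\mapsto\pm ij$, and $\gamma^2$ sends $j\mapsto-j$. This is a contradiction.

### 8.3. $a$ is symmetric

Translate so that $a$ is even. Replacing $(\kappa,c')$ by $(-\kappa,-c')$, assume $\kappa>0$.

**We show that $c=c'$.** Suppose not. The following argument uses only $G\cup\tau G$, where $\omega$ vanishes. So by symmetry we may assume $c\ne0$.

Put $d=-c/2$, and write $f=h\circ D_M(X,d)$ with $M$ maximal. Then $M\ge4$ is a power of $2$, and no right factor of $h$ continues $\{\pm2d^{M/2}\}$. For roots $v$ of $h$, let $\eta_v$ and $\lambda_v$ be the characters of $\sqrt{v^2-4d^M}$ and $\sqrt{v+2d^{M/2}}$.

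*Claim. Some $\sigma\in\tau G$ fixes $v_0$, has $\eta_{v_0}(\sigma)=1$, and has $\lambda_v(\sigma)\ne\lambda_{v_0}(\sigma)$ at every other fixed root $v$.*

The element $\tau$ fixes $v_0$ and at most one other root $v'$. It has $\eta_{v_0}=\lambda_{v_0}=0$ and $\lambda_{v'}=1$. So an element of $\tau N_h$ works, unless $\eta_{v_0}$ equals $0$ or $\lambda_{v_0}+\lambda_{v'}$ on $N_h$. In those cases $\eta$ is diagonal on a nontrivial block, and there are three possibilities.

- If $h$ is symmetric, then $\eta$ or $\eta+\lambda+\rho\lambda$ is split. By Lemma 4(a), $\rho\eta=\eta$. So the quadratic factor continues the pair, a contradiction.
- If $h$ is not symmetric and has a big right factor, use Lemma 6(c) when $\eta$ is split. Otherwise use Lemma 6(a) and multiply by an element of $N_h$.
- In the remaining case, Lemma 4(c) gives a factor that continues the pair, a contradiction.

This proves the claim.

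The element $\sigma$ acts on the roots of $f$ above $v_0$ as a rotation. Multiplying by a power of $\iota^{\deg h}$, we make this action trivial. Then $\lambda_v(\sigma)=1$ at the other fixed roots $v$. Since $v+2d^{M/2}=D_{M/2}(x,d)^2$ and $D_{M/2}$ is even, $\sigma$ fixes no root of $a$ above them. So its fixed roots of $a$ form the block $B$ above $v_0$, and $\chi_z(\sigma)=0$ on $B$.

If $\gamma\in N_a$ has $\ell(\gamma)=0$ on $B$, then $\sigma\delta\gamma$ is a derangement. Hence $\chi'_z(\sigma)=0$ on $B$, and $\ell'_0$ lies in the span of the $\ell_z$ with $z\in B$. For $M\ge8$ these $\ell_z$ coincide, and for $M=4$ we have $B=\{\pm z_0\}$.

Evaluating at $\delta$, we find that $[c']+[c]$ or $[c']+[-c]$ is split. Lemma 4(a) gives $c'=-c$. But then $\chi'_z(\sigma)=1+\chi_{-z}(\sigma)=1$, because $\sigma$ negates $\sqrt{-1}$. This contradiction proves $c=c'$.

**The twist.** If $\kappa=1$, then $f=g$. Otherwise $g=f(\sqrt2X)$ and $8\mid n$. Write $f=a_1\circ D_4(X,d)$. Put $m_1=n/4$, and now let $\delta=\iota^{m_1}$. Let $P\le\operatorname{Mon}(f)$ consist of the elements $v$ that act above each root $w$ of $a_1$ as a power $\delta^{\ell_w(v)}$, with $\ell_w(v)\in\mathbb Z/4$.

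The roots of $a_1$ fixed by $\tau_5$ are those with labels $im_1/4$, where $i\in\mathbb Z/4$, and $i$ is even if $4\nmid m_1$. Above such a root, $\tau_5$ acts as $\delta^i$ on $\mathcal X$ and as $\delta^{i+2}$ on $\mathcal Y$.

The functions $F(i)=\ell_{im_1/4}(v)$ form a translation-invariant module containing the constants. By (F1), the value set of $i+F(i)$ is stable under adding $2$.

We claim that $F(i+2)=F(i)$. This is immediate if $4\nmid m_1$, or if $F$ is constant mod $2$. Applying the latter case to $2F$ shows that $F$ mod $2$ has period $2$. So it also applies to $F(i+1)-F(i)$, and $F(i+2)-F(i)$ is a constant, equal to $0$ or $2$. If it is $2$, then $F(i)=\pm i+\text{const}$. The module then contains $-i$, for which the value set is a single point. This is impossible, so the claim holds.

Thus $\{w:\ell_w=\ell_0\}$ is a block of even size. If $d\ne0$, Lemma 3 shows that $D_8(X,d)$ is a right factor of $f$, and (II) holds.

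Let $d=0$. Then the class $[0]$ mod $4$ is diagonal on this block. If $a_1$ is symmetric with centre $\beta$, Lemma 4 gives $2([0]-[2\beta])=0$. So $\beta=0$ and $f\in\mathbb Q[X^8]$, which is (II).

Otherwise choose a minimal block inside this block, with right factor $e$. Each possibility for $e$ gives a contradiction.

- If $e$ is Dickson of odd degree $q$, Lemma 4(c) makes $X^q$ a right factor of $f$.
- If $e$ is nonsolvable, Lemma 6(a) gives an element of $\tau_5G$ that fixes exactly one root of $a_1$. Multiply it by a power of $\delta$ so that it acts trivially on the fibre of $\mathcal X$ there. It then has no fixed point in $\mathcal Y$.
- If $\deg e=4$, the preimage of $T$ acts on the $16$ roots above the block as a central extension of a quotient of $T$ by $\langle\delta\rangle\cong\mathbb Z/4$. The fourth power map then defines a $K$-invariant homomorphism $T\to\langle\delta^2\rangle$. It is nontrivial on $\rho^2$, which has order $8$. This contradicts $T=[T,K]$.

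This completes the proof of the theorem. ∎
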